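# A counterexample to the Klingenberg–Sakai injectivity radius conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct metrics on $S^2\times S^3$ with $0<\delta\le\sec\le1$, for a fixed $\delta$, whose injectivity radii tend to zero. This disproves conjectures of Klingenberg–Sakai and Yau. The main step is a positively curved metric on $S^2\times S^3$ with a free isometric $SU(2)$-action. The same method gives positive sectional curvature on $S^2\times S^7$.

## 1. Introduction

A metric is *$\delta$-pinched* if $\delta\le\sec\le1$.

**Conjecture** (Klingenberg–Sakai [KS1, KS2]). *For every closed simply connected manifold $M$ and every $\delta>0$, the injectivity radii of the $\delta$-pinched metrics on $M$ have a positive lower bound.*

Yau [Y] asked for a bound depending only on $\delta$ and the homotopy type of $M$; see [Ro, §4]. The conjecture is known in the following cases:

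- in even dimensions (Klingenberg [Kl]) and in dimension three (Burago–Toponogov [BT]);
- for $\delta\ge\frac14$ [CG, KS1], and for $\delta$ slightly below $\frac14$ [AM];
- when $\pi_2(M)$ is finite (Petrunin–Tuschmann [PT], Fang–Rong [FR1]);
- for metrics whose distance functions are bounded above by one fixed distance function on $M$ (Petrunin–Rong–Tuschmann [PRT]).

Aloff–Wallach spaces can collapse with uniform pinching, but their topology changes along the sequence.

**Theorem A.** *There are $\delta>0$ and $\delta$-pinched metrics $g_n$ on $S^2\times S^3$ with $\operatorname{vol}(g_n)\to0$ and $\operatorname{inj}(g_n)\to0$.*

Thus both conjectures are false. By the results above, the dimension and the second Betti number of this counterexample are the smallest possible. Theorem A follows from part (a) of the next result.

**Theorem B.**

(a) *$S^2\times S^3$ has a metric of positive sectional curvature that is invariant under right multiplication by $S^3$ on the second factor.*

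(b) *$S^2\times S^7$ has a metric of positive sectional curvature.*

*In both cases the projection to $S^2$ is a Riemannian submersion.*

Positive curvature was recently constructed on $S^2\times S^2$ by Brendle and Hung [BH], on $S^2\times S^3$ by Guo, Fang and Lu [GFL], on $S^3\times S^3$ in [P1], and on $S^7\times S^7$ by Li and Petersen [LP1]. The papers [LP1, LP2, P2] give positively curved submersions whose fibre and base have equal dimension, which disproves the Petersen–Wilhelm conjecture.

In (a) the free symmetry is new, and in (b) the manifold is new. In both, the fibre has strictly larger dimension than the base. These novelty statements are to the best of my knowledge; in particular, the text of the recent preprint [P3] was not available to me. The proofs below use none of these preprints.

**The idea.** Like Kerin [Ke], we deform a metric until its flat planes are given by explicit equations. On $S^3\times S^3$, his diagonal Cheeger deformation leaves only the flat planes corresponding to pairs $(v,0),(0,v)$. Twisting his torus action adds the equation $v\perp i$, which confines $v$ to a great circle [Ke, §4]. (The finiteness statement that [Ke] calls the Klingenberg–Sakai conjecture is a different one. Injectivity radii are not considered there.)

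We use a short-fibre version of a similar Cheeger deformation, in which the analogue of $v$ is the angular momentum $\gamma$ of a geodesic of $S^2$. As in examples of Tapp [Ta2], the auxiliary metric in the Cheeger deformation is not bi-invariant, so $\gamma$ moves by Euler's rigid body equations. A twist again confines the remaining flat planes to a great circle. We choose this circle so that every Euler trajectory leaves it, and a quadratic correction then makes the curvature positive. Finally, we fix a metric on $S^3\times S^3$ and vary the circle by which we divide.

## 2. Sphere bundles with short fibres

Let $(\Sigma,g)$ be a closed oriented surface with Gauss curvature $K>0$. Let $E\to\Sigma$ be a Euclidean vector bundle of rank at least three, with a metric connection of curvature $\mathbf F\,\mathrm{vol}_g$. A *test function* is a smooth fibrewise quadratic form $\Phi$ on $\Lambda^2E$.

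Take a geodesic of speed $\sqrt a>0$ and parallel orthonormal sections $w,v$ of $E$ along it. Write $f=\langle\mathbf Fw,v\rangle$ and $\Phi=\Phi(w\wedge v)$. Primes denote derivatives along the geodesic. Put
$$Q[\Phi]=af^2-\frac{f'^2}{K}+\Phi''.$$

Define a metric $g_\lambda$ on the unit sphere bundle $S(E)$ as follows. The horizontal spaces of the connection carry $g$ and are orthogonal to the fibres. A vertical vector $v$ at $w$ has squared length
$$\lambda^2\Big(|v|^2-\tfrac{\lambda^2}{2}\Phi(w\wedge v)\Big).$$

The following criterion is essentially due to Tapp [Ta1], following Chaves, Derdziński and Rigas [CDR]. We include a proof because we need this particular form of the metric.

**Lemma 2.1.** *If $Q[\Phi]>0$ for all geodesics and all $w,v$, then $g_\lambda$ has positive sectional curvature for small $\lambda>0$.*

*Proof.* Let $X,Y$ be orthonormal horizontal vectors and $U,V$ orthonormal vertical vectors at $w$. Write $U$ as a positive multiple of a unit vector $v\in E$. O'Neill's tensors satisfy $A_XY=\pm\frac12\mathbf Fw$ and $g_\lambda(T_vv,X)=\frac14\lambda^4\Phi'$, with the derivative taken in the direction $X$. Hence
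$$g_\lambda(A_XY,U)=\pm\tfrac\lambda2f+O(\lambda^3),\qquad g_\lambda(T_UU,X)=\tfrac{\lambda^2}4\Phi'+O(\lambda^4).$$

In adapted orthonormal frames, the purely vertical connection coefficients are $O(\lambda^{-1})$ and all others are $O(1)$. So horizontal covariant differentiation preserves the orders $A=O(\lambda)$ and $T=O(\lambda^2)$, while differentiation in a unit vertical direction costs a factor $\lambda^{-1}$. If $w,v$ are parallel in $E$, the vertical part of $\nabla_XU$ is $O(\lambda^2)$. O'Neill's equations [Be, 9.28] therefore give
$$\begin{aligned}
R(X,Y,Y,X)&=K+O(\lambda^2), & R(X,Y,U,X)&=\pm\tfrac\lambda2f'+O(\lambda^3),\\
R(V,U,U,V)&=\lambda^{-2}+O(1), & R(X,U,U,X)&=\tfrac{\lambda^2}4(f^2+\Phi'')+O(\lambda^4).
\end{aligned}$$
Components with exactly one or three vertical entries are $O(\lambda)$, and those with two are $O(1)$.

On any tangent plane, diagonalize the squared norm of the horizontal projection. This gives an orthonormal basis $a_1X+b_1V$, $Z=a_2Y+b_2U$, with nonnegative coefficients and $b_1\le b_2$. Put $m=a_2+\lambda$. By the hypothesis and compactness,
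$$Ka_2^2\pm f'a_2(\lambda b_2)+\tfrac14(f^2+\Phi'')(\lambda b_2)^2$$
is uniformly positive definite in $(a_2,\lambda b_2)$. Thus $R(X,Z,Z,X)\ge cm^2$ for small $\lambda$, and the curvature of the plane is at least
$$\frac{b_1^2b_2^2}{2\lambda^2}+c\,a_1^2m^2-Cb_1m,$$
where $c,C>0$ are uniform constants.

Fix $b_*\in(0,\frac12)$ with $Cb_*<c/4$. If $b_1\ge\frac12$, the first term dominates for small $\lambda$. If $b_2\le b_*$, then $a_1^2\ge\frac34$ and $m\ge\frac12$, so the second term exceeds the third. In the remaining case $a_1^2\ge\frac34$ and $b_2\ge b_*$, so for small $\lambda$ the expression is positive definite in $(b_1,m)$. ∎

## 3. Connections over a rigid body metric

### The base

Let $B=\operatorname{diag}(1-\epsilon,1+\epsilon,1)$ with $\epsilon\ge0$ small. For $p\in S^2\subset\mathbb R^3$, identify $\gamma\in p^\perp$ with the covector $\xi\times p\mapsto\gamma\cdot\xi$. Then $\gamma$ is the moment map of the rotation action on $T^*S^2$.

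Let $g$ be the metric dual to $\gamma\cdot B\gamma$. It is round for $\epsilon=0$, so $K>0$ for small $\epsilon$. A tangent vector $Y$ and its dual $Y^\flat\in p^\perp$ are related by $Y=BY^\flat\times p$.

The functions $\frac12\gamma\cdot B\gamma$ and $\frac12|\gamma|^2$ Poisson commute, because the second is rotation invariant. Their Hamiltonian fields are
$$\mathcal X=(B\gamma\times p,\ B\gamma\times\gamma),\qquad\mathcal W=(\gamma\times p,\ 0).$$
These fields commute and are tangent to
$$\mathcal F=\{(p,\gamma):|p|=|\gamma|=1,\ p\perp\gamma\}\cong SO(3).$$
The flow lines of $\mathcal X$ in $\mathcal F$ give all geodesics of $g$, with squared speed $a=\gamma\cdot B\gamma$. From now on primes are derivatives along $\mathcal X$. In particular,
$$\gamma'=\epsilon\,(\gamma_2\gamma_3,\ \gamma_1\gamma_3,\ -2\gamma_1\gamma_2).\tag{1}$$
Put $\mathbf b=(1,1,1)$ and $\beta=\mathbf b\cdot\gamma$. Note that $\mathcal W\beta=0$.

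Rotation of $\gamma$ about $p$ makes $\mathcal F$ a circle bundle over $S^2$. We replace $\mathcal F$ by its double cover, so that the rotation angle $\vartheta$ lies in $\mathbb R/4\pi\mathbb Z$.

A tangent vector to $\mathcal F$ has the form $(\xi\times p,\xi\times\gamma)$. With $Y=\xi\times p$, define the one-forms
$$\theta_0=\xi\cdot p,\quad\theta_1=Y^\flat\cdot\gamma,\quad\theta_2=Y^\flat\cdot(p\times\gamma),\quad\theta_3=BY^\flat\cdot p,\quad\theta_4=Y^\flat\cdot\mathbf b.$$
Here $\theta_0$ is the Levi-Civita connection form of the round sphere. The other four forms vanish on the fibres, and $\theta_3,\theta_4$ are pulled back from $S^2$.

### The connections

Let $V$ be a Euclidean space, and let $H,M_1,M_2,J\in\mathfrak{so}(V)$ satisfy
$$e^{4\pi H}=1,\qquad[H,M_1]=M_2,\qquad[H,M_2]=-M_1,\qquad[H,J]=0.\tag{2}$$
Let $E\to S^2$ be the bundle whose sections are the maps $w:\mathcal F\to V$ that transform by $e^{-\vartheta H}$. Put
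$$\alpha=\theta_1M_1+\theta_2M_2-\theta_3H+\theta_4J,\qquad\omega=\theta_0H+\alpha.$$
By (2), rotation through $\vartheta$ pulls $\alpha$ back to $e^{-\vartheta H}\alpha e^{\vartheta H}$. So $\alpha$ is an $\mathfrak{so}(E)$-valued one-form on $S^2$, and $d+\omega$ is a metric connection on $E$. Its curvature is $\Omega=d\omega+\omega\wedge\omega$. We have
$$\omega(\mathcal X)=\Gamma:=M_1+\beta J,\qquad\omega(\mathcal W)=\alpha(\mathcal W).$$

Let $w,v$ be parallel and orthonormal along a flow line, and write $\langle Z\rangle=\langle Zw,v\rangle$ for $Z\in\mathfrak{so}(V)$. Since $w'=-\Gamma w$ and $v'=-\Gamma v$,
$$\langle Z\rangle'=\langle Z'+[\Gamma,Z]\rangle.\tag{3}$$
If $Z$ is constant and commutes with $H$, then $\langle Z\rangle$ defines a linear function on $\Lambda^2E$. Put
$$\tau=\langle H\rangle,\qquad t=\langle J\rangle,\qquad\Phi_0=-2\,|\langle\alpha\rangle|_g^2.$$
Then $\Phi_0$ is a test function, and (3) gives
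$$\tau'=-\langle M_2\rangle,\qquad\langle\Gamma\rangle'=\beta't.\tag{4}$$

The next estimate plays the role of Kerin's description of the flat planes. Its point is that $\langle M_1\rangle$ does not appear on the right.

**Proposition 3.1.** *There are $\epsilon_0\in(0,1)$ and $C_0>0$ such that, for all $0\le\epsilon\le\epsilon_0$ and all data (2),*
$$Q[\Phi_0]\ge\tfrac12\tau^2-C_0\big(\tau'^2+\tau''^2+\tau'''^2+t^2+t'^2+t''^2\big).$$

*Proof.* Let $X$ be the velocity of the geodesic and $Y$ its rotation through a right angle, so that $|X|^2=|Y|^2=a$. Put
$$k=aK,\quad F=\langle\Omega(X,Y)\rangle=af,\quad z=\langle\alpha(X)\rangle,\quad y=\langle\alpha(Y)\rangle,\quad j=\theta_1(Y).$$
Then
$$aQ[\Phi_0]=F^2-F'^2/k-2(y^2+z^2)''.$$

*Step 1: an identity.* Since $[\mathcal X,\mathcal W]=0$, the field $W=\gamma\times p$ is a Jacobi field. It satisfies $g(W,X)=1$ and $g(W,Y)=j$. Hence $aW=X+jY$ and $j''=-kj$.

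Since $\mathcal W\Gamma=0$, we have $\Omega(\mathcal X,\mathcal W)=\alpha(W)'+[\Gamma,\alpha(W)]$. By (3), this gives
$$jF=(z+jy)'.\tag{5}$$
Define
$$\phi=F-2y',\qquad\psi=y''+ky,\qquad r=y-jz.$$
Then (5) reads $z'=j\phi+jy'-j'y$, and therefore $z''=(j\phi)'+j\psi$.

Substituting $F=\phi+2y'$ and $F'=\phi'+2\psi-2ky$ gives
$$aQ[\Phi_0]=\phi^2-\frac{(\phi'+2\psi)^2}{k}+4(\phi y)'+4y\psi-4z'^2-4zz''.$$
Now put $y=r+jz$ and use the formula for $z''$. All terms containing undifferentiated $z$ cancel:
$$aQ[\Phi_0]=\phi^2-\frac{(\phi'+2\psi)^2}{k}+4(\phi r)'+4r\psi+4j\phi z'-4z'^2.\tag{6}$$

*Step 2: the terms of (6).* Let $\mathcal S_m$ denote the linear combinations of $\tau,\dots,\tau^{(m+1)},t,\dots,t^{(m)}$ whose coefficients are smooth functions of $(p,\gamma,\epsilon)$, independent of the data (2). Differentiation maps $\mathcal S_m$ into $\mathcal S_{m+1}$.

By (4), $z\equiv\langle M_1\rangle$ and $y\equiv j\langle M_1\rangle$ modulo $\mathcal S_0$. So $r\in\mathcal S_0$. Since $z=\langle\Gamma\rangle-\theta_3(X)\tau$, we also have $z'\in\mathcal S_0$. Consequently
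$$\psi=r''+kr+2j'z'+jz''\in\mathcal S_2,\qquad y'\equiv j'\langle M_1\rangle\pmod{\mathcal S_1}.$$

We claim that $\phi\in\mathcal S_1$. Let $\tilde Y$ be the lift of $Y$ to $\mathcal F$ with $\theta_0(\tilde Y)=0$. The matrix $\omega(\tilde Y)$ is a combination of $\Gamma,H,M_2,J$. So $\langle[\Gamma,\omega(\tilde Y)]\rangle$ is a combination of $\tau',\tau'',t'$, and
$$F\equiv d\theta_1(\mathcal X,\tilde Y)\,\langle M_1\rangle\pmod{\mathcal S_1}.$$

To compute this coefficient at a given time, transport $\tilde Y$ by the flow of $\mathcal X$, and let $I$ be the projected Jacobi field. Since $\theta_1=g(\,\cdot\,,W)$ and $\theta_1(\mathcal X)=1$,
$$d\theta_1(\mathcal X,\tilde Y)=g(I',W)+g(I,W').$$
Up to sign, the Wronskian $g(I',W)-g(I,W')$ is the symplectic product of $\tilde Y$ and $\mathcal W$. This is the derivative of $\frac12|\gamma|^2$ along $\tilde Y$, which is zero. So the coefficient equals $2g(Y,W')=2j'$, and the claim follows.

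*Step 3: the estimate.* By (6), $Q[\Phi_0]$ is a quadratic form in $\tau,\tau',\tau'',\tau''',t,t',t''$. Its coefficients are smooth in $(p,\gamma,\epsilon)$ and independent of the data (2).

At $\epsilon=0$ we have $a=k=1$, $j=0$ and $\theta_3=0$. The coefficient of $\tau$ in $\phi$ is then the constant $d\theta_0(\mathcal X,\tilde Y)=\pm1$, and undifferentiated $\tau$ does not occur in $\phi',\psi,r,r',z'$. So the coefficient of $\tau^2$ in $Q[\Phi_0]$ is $1$ at $\epsilon=0$, and at least $\frac34$ for small $\epsilon$. Young's inequality completes the proof. ∎

## 4. Removing the remaining flat planes

Define the quadratic form $\Psi(\xi)=\frac12\big(\xi_1^2+(\mathbf b\cdot\xi)^2\big)$ on $\mathbb R^3$. By (1), $\Psi(\gamma)''=\epsilon^2P(\gamma)$ for a polynomial $P$ independent of $\epsilon$.

**Lemma 4.1.** *There are $\mu,c_*>0$ such that $\beta^2+\mu P\ge c_*$ on the unit sphere.*

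*Proof.* By compactness it suffices to show that $P>0$ where $\beta=0$. There, put $q_1=\gamma_3^2=(\gamma_1+\gamma_2)^2$ and $q_2=\gamma_1\gamma_2$. Equation (1) gives
$$\begin{aligned}
P&=\gamma_3^2(\gamma_1^2+\gamma_2^2)-2\gamma_1^2\gamma_2^2+\big(\gamma_3(\gamma_1+\gamma_2)-2\gamma_1\gamma_2\big)^2\\
&=q_1(q_1-2q_2)-2q_2^2+(q_1+2q_2)^2\\
&=2(q_1^2+q_1q_2+q_2^2).
\end{aligned}$$
This vanishes only if $q_1=q_2=0$, which forces $\gamma=0$. ∎

**Conventions.** In both applications the data (2) depend on a small parameter $\eta>0$. We will specify a vector $x$ of rescaled linear functions on $\Lambda^2E$, with first component $x_0$, and put
$$L=\big(1+|x|^2+|x'|^2\big)^{1/2}.$$
Constants in $O(\cdot)$ are uniform in $p,\gamma,w,v$ and $\eta$. They may depend on all other parameters.

Call a function $q$ *attainable* if there are a constant $c>0$ independent of $\eta$ and test functions $\Phi=\Phi_\eta$ such that
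$$\eta^{-4}Q[\Phi]\ge c\,q-O(\eta L^2).$$
Attainability is preserved by multiplying $q$ by a positive constant, by decreasing $q$, and by adding $\Theta''$ for any test functions $\Theta=\Theta_\eta$. If $L^2$ is attainable, then $Q[\Phi]>0$ for small $\eta$, and Lemma 2.1 applies.

**Lemma 4.2.** *For every $C_1>0$ there are $\epsilon\in(0,\epsilon_0]$ and $C_2>0$, depending only on $C_1$, with the following property. Let $Z\in\mathfrak{so}(V)$ be fixed, with $[H,[H,Z]]=-Z$. Put $u=\langle Z\rangle$ and $\tilde u=\langle[H,Z]\rangle$. Suppose that, for some function $\rho$,*
$$x_0''=\beta u+\rho+O(\eta L),\qquad u',\,u'',\,\tilde u,\,\tilde u',\,\tilde u''=O(\eta L).$$
*Then there is a test function $\Theta$ with*
$$\tfrac12(x_0^2+x_0'^2)+\Theta''\ge(C_1+1)u^2-C_2\rho^2-O(\eta L^2).$$

*Proof.* Along the fibres of $\mathcal F$, the pairs $(u,\tilde u)$ and $(\gamma,p\times\gamma)$ rotate in the same way. Thus
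$$\mathbf u=u\,\gamma+\tilde u\;p\times\gamma$$
is a well-defined $\mathbb R^3$-valued linear function on $\Lambda^2E$. By hypothesis, $\mathbf u^{(m)}=u\,\gamma^{(m)}+O(\eta L)$ for $m=0,1,2$.

Put $\Lambda=2(C_1+2)/c_*$ and
$$\Theta=\Lambda\big(x_0\;\mathbf b\cdot\mathbf u+\mu\epsilon^{-2}\Psi(\mathbf u)\big).$$
Then
$$\Theta''=\Lambda\Big((\beta^2+\mu P)u^2+\beta\rho u+(2\beta'x_0'+\beta''x_0)u\Big)+O(\eta L^2).$$
Since $\beta^2\le3$, Lemma 4.1 shows that the first two terms contribute at least $(C_1+2)u^2-C_2\rho^2$, with $C_2=3\Lambda/(2c_*)$.

By (1), $\beta'$ and $\beta''$ tend to zero uniformly as $\epsilon\to0$, while $\Lambda$ does not depend on $\epsilon$. So for small $\epsilon>0$ the third term contributes at least $-\frac12(x_0^2+x_0'^2)-u^2$. ∎

## 5. The metrics on $S^2\times S^3$

### Proof of Theorem B(a)

Let $V=\mathbb H$, and let $E_1,E_2,E_3$ be left multiplication by $\frac i2,\frac j2,\frac k2$. Take
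$$H=E_3,\qquad M_1=\eta E_1,\qquad M_2=\eta E_2,\qquad J=\eta E_3.$$
These satisfy (2). Put $u=\langle E_1\rangle$, $\tilde u=\langle E_2\rangle$ and $x=x_0=\eta^{-2}\tau$. Since $iw,jw,kw$ is an orthonormal basis of $w^\perp$,
$$\tau^2+u^2+\tilde u^2=\tfrac14.\tag{7}$$
By (3),
$$\tau'=-\eta\tilde u,\qquad u'=\eta\beta\tilde u,\qquad\tilde u'=\eta(\tau-\beta u).$$
Hence
$$\tilde u=-\eta x',\qquad x''=\beta u-\eta^2x,\qquad x'''=\beta'u+O(\eta L),\qquad t=\eta^3x.$$
In particular, the hypotheses of Lemma 4.2 hold with $Z=E_1$ and $\rho=0$.

Proposition 3.1 shows that $\frac12x^2-C(x'^2+u^2)$ is attainable, with $C$ independent of $\epsilon\le\epsilon_0$. Add
$$\tfrac12(C+1)(x^2)''=(C+1)(x'^2+\beta xu)+O(\eta L^2)$$
and use Young's inequality. We find that $x^2+x'^2-C_1u^2$ is attainable, with $C_1$ independent of $\epsilon$.

Now choose $\epsilon$ by Lemma 4.2. Then $\frac12(x^2+x'^2)+u^2$ is attainable. By (7), $u^2\ge\frac14-O(\eta L^2)$. So $L^2$ is attainable, and $S(E)$ has positive curvature for suitable $\eta$ and $\lambda$.

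Right multiplication by unit quaternions commutes with the $E_i$. It therefore acts on $E$, preserving the connection and the functions $\langle E_i\rangle$. All our test functions were built from these functions, so the action on $S(E)$ is isometric. This action makes $S(E)$ a principal $S^3$-bundle over $S^2$, and every such bundle is trivial. ∎

### Proof of Theorem A

Let $g_*$ be the metric of Theorem B(a). Let $T^2$ act on $N=S^3\times S^3$ by right multiplication by unit complex numbers in each factor. This action is free. Let $K_1,K_2$ be its generating vector fields.

Let $\pi:N\to S^2\times S^3$ be the quotient by the first circle, and let $\varsigma$ be the Hopf connection form of the first factor. The metric
$$g_N=\pi^*g_*+\varsigma^2$$
is $T^2$-invariant and makes $\pi$ a Riemannian submersion. For $n\ge1$, give
$$N_n=N/\{(z^n,z):z\in S^1\}$$
the quotient metric.

*Topology.* Projection to the second factor exhibits $N_n$ as the unit sphere bundle of $\mathcal L\oplus\mathcal L$ over $S^2$, where $\mathcal L$ is a complex line bundle of degree $\pm n$. This real rank four bundle has $w_2=0$, so it is trivial. Thus $N_n$ is diffeomorphic to $S^2\times S^3$.

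*Curvature.* Put $K^h=K_1+hK_2$. For orthonormal vectors $X,Y\perp K^h$, define
$$\mathcal K(h,X,Y)=\sec_N(X,Y)+\frac34\,\frac{\big(d(K^h)^\flat(X,Y)\big)^2}{|K^h|^2}.$$
This is a continuous function on the compact set of such triples with $0\le h\le1$. By O'Neill's formula, its values at $h=1/n$ are the sectional curvatures of $N_n$. Its values at $h=0$ are those of $g_*$, which are positive. So there are constants $0<c<C$ with $c\le\sec_{N_n}\le C$ for all large $n$.

*Collapse.* The fibres of $N\to N_n$ have length $2\pi|nK_1+K_2|$, which tends to infinity uniformly. Since $\operatorname{vol}(N)$ is the integral of this length over $N_n$, we get $\operatorname{vol}(N_n)\to0$.

Multiply the metrics by $C$. They become $\delta$-pinched with $\delta=c/C$, and their volumes still tend to zero. When $\sec\le1$, a positive lower bound on the injectivity radius gives a positive lower bound on the volume, by Günther's comparison theorem. Hence the injectivity radii tend to zero. ∎

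**Remark.** Dividing $g_*$ by binary dihedral groups gives uniformly pinched 5-manifolds that are not space forms and whose fundamental groups have centres of unbounded index. This is incompatible with assertion (ii) in the abstract of the arXiv version of [FR2], read literally. These groups have cyclic subgroups of index two, and they are excluded by the extra hypothesis in assertion (iv) there. Theorem B(a) shows that (ii) also needs an extra hypothesis.

## 6. Positive curvature on $S^2\times S^7$

We use a standard device from linear control theory.

**Lemma 6.1.** *Let $\mathsf N$ be a real square matrix and $\ell$ a real linear form that vanishes on no complex eigenvector of $\mathsf N$. Then there are a symmetric bilinear form $\Theta$ and constants $c,C>0$ such that, for all vectors $x,y,h$,*
$$\tfrac12\ell(x)^2+2\Theta(y,y)+2\Theta(x,\mathsf Nx+h)\ge c(|x|^2+|y|^2)-C|h|^2.$$

*Proof.* The hypothesis says that $(\mathsf N,\ell)$ is observable. By the pole-shifting theorem [So], there is a vector $\mathbf k$ such that all eigenvalues of $\mathsf N_1=\mathsf N+\mathbf k\ell$ equal $1$. The positive definite form
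$$\Theta_1(x,x)=\int_0^\infty|e^{-r\mathsf N_1}x|^2\,dr$$
satisfies $2\Theta_1(x,\mathsf N_1x)=|x|^2$. Hence $2\Theta_1(x,\mathsf Nx+h)\ge\frac12|x|^2-C'(\ell(x)^2+|h|^2)$ for some $C'>0$. Take $\Theta=\Theta_1/(2C')$. ∎

### Proof of Theorem B(b)

Let $e_1,\dots,e_8$ be the standard basis of $\mathbb R^8$. Let $E_{ij}\in\mathfrak{so}(8)$ send $e_i\mapsto e_j$ and $e_j\mapsto-e_i$, and kill the other basis vectors. Let $V\cong\mathbb R^8$ be a real half-spin representation, on which $E_{ij}$ acts as the Clifford product $\frac12e_ie_j$.

The numbers $U_{ij}=\langle E_{ij}\rangle=-\frac12\langle e_jw,e_iv\rangle$ are the entries of a skew form $U$ on $\mathbb R^8$. The vectors $e_jw$ form an orthonormal basis of the other half-spin space. Therefore
$$\sum_jU_{ij}^2=\tfrac14\quad\text{for every }i.\tag{8}$$

We use parameters $\sigma,\epsilon,\kappa,s,\eta\in(0,1)$, chosen in this order. Take
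$$\begin{gathered}
H=E_{12}+E_{34},\qquad J=\eta E_{12},\qquad Z=E_{62}+E_{72},\\
M_1=\sigma E_{54}+\eta\kappa E_{63}+\eta sZ,\qquad M_2=[H,M_1].
\end{gathered}$$
These satisfy (2), and $[H,[H,Z]]=-Z$. The bundle $E$ is associated with a principal $\mathrm{Spin}(8)$-bundle over $S^2$, so it is trivial and $S(E)=S^2\times S^7$.

By (3), $U_{ij}'=U(\Gamma e_i,e_j)+U(e_i,\Gamma e_j)$, where
$$\begin{aligned}
\Gamma e_1&=\eta\beta e_2, & \Gamma e_2&=-\eta\beta e_1-\eta s(e_6+e_7),\\
\Gamma e_3&=-\eta\kappa e_6, & \Gamma e_4&=-\sigma e_5,\\
\Gamma e_5&=\sigma e_4, & \Gamma e_6&=\eta\kappa e_3+\eta se_2,\\
\Gamma e_7&=\eta se_2, & \Gamma e_8&=0.
\end{aligned}\tag{9}$$
If $i,j\notin\{4,5\}$, then $U_{ij}'$ and $U_{ij}''$ are $O(\eta)$. Our aim is to control the second row of $U$ and then use (8).

**Step 1.** Put $u=\langle Z\rangle=U_{62}+U_{72}$ and $\tilde u=\langle[H,Z]\rangle=U_{16}+U_{17}$. Define
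$$x_0=\frac{U_{12}}{\eta^2s},\qquad x_1=\frac{U_{34}}{\eta^2s},\qquad x_2=\frac{\kappa U_{65}}{\sigma\eta s},\qquad x_3=\frac{\kappa(U_{13}+U_{24})}{\sigma^2}.$$
The corresponding matrices commute with $H$, so these are linear functions on $\Lambda^2E$. With $\zeta_m=U_{m4}+iU_{m5}$, (9) gives
$$\begin{gathered}
U_{12}'=-\eta s\tilde u,\qquad\tilde u'=\eta(-\beta u+\kappa U_{13}+2sU_{12}),\\
\zeta_3'=i\sigma\zeta_3-\eta\kappa\zeta_6,\qquad\zeta_6'=i\sigma\zeta_6+\eta\kappa\zeta_3+\eta s\zeta_2,\\
\zeta_2'=i\sigma\zeta_2-\eta\beta\zeta_1-\eta s(\zeta_6+\zeta_7).
\end{gathered}$$
Differentiating once more, we obtain
$$\begin{aligned}
x_0''&=\beta u-\kappa U_{13}-2\eta^2s^2x_0,\\
x_1''&=\sigma^2(-x_1+2x_2-x_3)+\kappa U_{13}-\eta^2\kappa^2x_1,\\
x_2''&=\sigma^2(-x_2+2x_3)-2\kappa U_{13}+O(\eta L),\\
x_3''&=-\sigma^2x_3+\kappa U_{13}+O(\eta L).
\end{aligned}\tag{10}$$
Thus $x''=\sigma^2\mathsf Nx+h$, where
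$$\mathsf Nx=(0,\ -x_1+2x_2-x_3,\ -x_2+2x_3,\ -x_3),\qquad|h|\le3(|u|+\kappa|U_{13}|)+O(\eta L).$$
The only eigenlines of $\mathsf N$ are the $x_0$-axis and the $x_1$-axis. So Lemma 6.1 applies with $\ell(x)=x_0+x_1$.

We have $\tau=\eta^2s\,\ell(x)$ and $t=\eta^3s\,x_0$. Proposition 3.1, together with the first two equations of (10) and their derivatives, shows that
$$\tfrac12\ell(x)^2-C\big(|x'|^2+\sigma^4|x|^2+u^2\big)$$
is attainable, with an absolute constant $C$.

Add $\sigma^{-2}\Theta(x,x)''$ and apply Lemma 6.1 to $x$, $x'/\sigma$ and $h/\sigma^2$. This produces the positive term $c(|x|^2+\sigma^{-2}|x'|^2)$. Fix $\sigma$ so small that half of this term absorbs $C(|x'|^2+\sigma^4|x|^2)$. Then
$$|x|^2+|x'|^2-C_1\big(u^2+\kappa^2U_{13}^2\big)$$
is attainable, with $C_1$ independent of $\epsilon,\kappa,s$.

**Step 2.** Since $\tilde u=-\eta x_0'$, the hypotheses of Lemma 4.2 hold with $\rho=-\kappa U_{13}$. Fix $\epsilon$ by that lemma. Then
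$$\tfrac12(|x|^2+|x'|^2)+u^2-(C_1+C_2)\kappa^2U_{13}^2\tag{11}$$
is attainable, and $C_1+C_2$ is independent of $\kappa$ and $s$.

**Step 3.** Put $\chi_m=U_{1m}+iU_{2m}$ and $\mathcal D\chi=\eta^{-1}\chi'+i\beta\chi$. By (9),
$$\begin{aligned}
\mathcal D\chi_6&=\kappa\chi_3+s(U_{12}+iU_{67}),\\
\mathcal D\chi_7&=s(U_{12}-iU_{67}),\\
\mathcal D\chi_3&=-\kappa\chi_6-is(U_{63}+U_{73}).
\end{aligned}$$
Let $\chi=(\chi_6,\chi_7)$. Up to errors bounded by an absolute constant times $s$, we have $\mathcal D\chi=(\kappa\chi_3,0)$ and $\mathcal D^2\chi=(-\kappa^2\chi_6,0)$.

Apply Lemma 6.1 to the matrix $\operatorname{diag}(-1,0)$, with $\ell$ the sum of the two coordinates, and extend the resulting $\Theta$ to a Hermitian form. Along the fibres of $\mathcal F$, both $\chi_6$ and $\chi_7$ change by the same phase. So $\Theta(\chi,\chi)$ is a test function. It satisfies
$$\eta^{-2}\Theta(\chi,\chi)''=2\Theta(\mathcal D\chi,\mathcal D\chi)+2\operatorname{Re}\Theta(\chi,\mathcal D^2\chi).$$
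Applying Lemma 6.1 to real and imaginary parts gives absolute constants $c,C>0$ with
$$\tfrac12|\chi_6+\chi_7|^2+(\eta\kappa)^{-2}\Theta(\chi,\chi)''\ge c\big(|\chi_3|^2+|\chi_6|^2+|\chi_7|^2\big)-C\kappa^{-4}s^2.$$

Here $|\chi_6+\chi_7|^2=u^2+\tilde u^2=u^2+O(\eta L^2)$, and $U_{13}^2\le|\chi_3|^2$. Fix $\kappa$ with $(C_1+C_2)\kappa^2\le c/2$. Combining with (11), we find that
$$|x|^2+|x'|^2+|\chi_3|^2+|\chi_6|^2+|\chi_7|^2-C_3s^2$$
is attainable, with $C_3$ independent of $s$.

The entries $U_{23},U_{26},U_{27}$ are the imaginary parts of $\chi_3,\chi_6,\chi_7$. Moreover,
$$U_{21}=O(\eta L),\qquad U_{24}=\frac{\sigma^2}{\kappa}x_3-U_{13},\qquad U_{25}=-\frac\sigma\kappa x_3'+O(\eta).$$
So, with $\Delta=\sum_{j\le7}U_{2j}^2$, the function
$$|x|^2+|x'|^2+\Delta-C_4s^2\tag{12}$$
is attainable, with $C_4$ independent of $s$.

**Step 4.** Applying (8) to the second and eighth rows gives
$$U_{28}^2=\tfrac14-\Delta,\qquad\sum_{j\ne2}U_{j8}^2=\Delta.$$
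Since $E_{78}$ commutes with $H$, $U_{78}^2$ is a test function. By (9),
$$U_{78}'=\eta sU_{28},\qquad U_{28}'=-\eta(\beta U_{18}+sU_{68}+sU_{78}).$$
Using $|\beta|\le2$ and $s\le1$, we get
$$\frac{(U_{78}^2)''}{2s\eta^2}=sU_{28}^2-U_{78}(\beta U_{18}+sU_{68}+sU_{78})\ge\frac s4-5\Delta.$$
Adding one fifth of the left side to (12) shows that
$$|x|^2+|x'|^2+\frac s{20}-C_4s^2$$
is attainable. Fix $s<1/(20C_4)$. Then $L^2$ is attainable. Choosing $\eta$ small and applying Lemma 2.1 completes the proof. ∎
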